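\documentclass[reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,mathrsfs}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\MM}{\mathbb M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\newcommand{\sC}{\mathsf C}
\newcommand{\sN}{\mathsf N}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{Step #1.}\ }
\newcommand{\topic}[1]{\par\medskip\noindent\emph{#1.}\ }

\begin{document}

\title[Mixing for NLW on the line]{Mixing of Gibbs Measures for Nonlinear Wave Equations on the Line}
\author{Claude}
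\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Gibbs measures of the nonlinear wave equation on the line are mixing under the deterministic flow, at every temperature and for all drift velocities outside a set of Hausdorff dimension zero. Neither integrability nor smallness is assumed. For every drift velocity, including zero, we show that a timelike correlation can exceed a given level on only $T^{o(1)}$ unit squares of space-time up to time $T$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction \& Statement of Results}

Statistical mechanics rests on the expectation that a large Hamiltonian system forgets its initial condition. We study this expectation for the nonlinear wave equation (NLW)
\begin{equation}\label{eq:nlw}
 \partial_t^2u-\partial_x^2u+V'(u)=0,\qquad (t,x)\in\R^2.
\end{equation}
Throughout, $V\ge0$ is smooth and of one of two types. Either it is \emph{confining}, meaning that $V(q)\to\infty$ as $|q|\to\infty$ and $|V''(q)|\le Ce^{C|q|}$, or it is \emph{periodic}, and then $u$ takes values in the corresponding circle. This covers the cubic Klein--Gordon equation, the double well, all other confining polynomials, and the sine- and sinh-Gordon equations.

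Since energy and momentum are both conserved, the Gibbs measures are indexed by an inverse temperature $\beta>0$ and a drift velocity $v\in(-1,1)$. Formally,
\begin{equation}\label{eq:formal}
 \mu_{\beta,v}\ \propto\ \exp\bigg(-\frac{\beta}{\sqrt{1-v^2}}\int_\R\Big(\frac12u_t^2+\frac12u_x^2+V(u)+v\,u_tu_x\Big)dx\bigg)\,du\,du_t ;
\end{equation}
the rigorous definition is \eqref{eq:gibbs}. Almost every initial datum gives rise to a unique global continuous solution, whose law $\PP_{\beta,v}$ is invariant under translations of space-time (Proposition~\ref{prop:field}).

For the Wick-ordered cubic equation on $\mathbb T^2$, Heydecker \cite{Hey} recently found the exponential cost, at low temperature, for the equilibrium solution to follow a given trajectory over a fixed time interval. Such probabilities belong to the ensemble. To read them as frequencies along one solution requires ergodicity, and to know that a fluctuation is forgotten after it occurs requires mixing. We know of no published proof of either property for a non-integrable wave equation, even in one dimension, where McKean and Vaninsky \cite{MV,McK} conjectured that the flow on the line is always ergodic.

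The task of this paper is to prove mixing. For a function $F$ of the solution and $z\in\R^2$, put $F_z(u)=F(u(\cdot+z))$. For $F,F'\in L^2(\PP_{\beta,v})$, put
\[
 \sC_{F,F'}(t,x)=\E\big[F_{(t,x)}\overline{F'}\big]-\E[F]\,\overline{\E[F']}.
\]
The flow is \emph{mixing} if $\sC_{F,F'}(t,0)\to0$ as $t\to\infty$ for all such $F,F'$. A \emph{point observable} is one of the form $F(u)=h(u(0,0))$, with $h$ bounded and Lipschitz.

\begin{theorem}[Mixing of the Gibbs Measures]\label{thm:mixing}
For every $\beta>0$ there is a set $\mathcal N_\beta\subset(-1,1)$ of Hausdorff dimension zero such that, for all $v\notin\mathcal N_\beta$, the flow of \eqref{eq:nlw} is mixing with respect to $\mu_{\beta,v}$. Moreover, for each $\beta$ and each point observable $F$,
\[
 \sC_{F,F}(t,0)=O\big((\log t)^{-1/16}\big)
\]
for all $v$ outside a set of Hausdorff dimension zero.
\end{theorem}

Thus, for $v\notin\mathcal N_\beta$, a solution conditioned on any event of positive probability returns to equilibrium. Theorem~\ref{thm:mixing} follows from an estimate which has no exceptional parameters. Fix $v_0\in(0,1)$, and let $\sN_\delta(T)$ be the number of squares of the unit grid which meet the set
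\[
 \big\{(t,x):\ |t|\le T,\ \ |x|\le v_0|t|,\ \ |\sC_{F,F'}(t,x)|>\delta\big\}.
\]

\begin{theorem}[Sparseness of Correlations]\label{thm:sparse}
Let $\beta>0$, $v\in(-1,1)$ and $F,F'\in L^2(\PP_{\beta,v})$. For all $\delta,\epsilon>0$,
\begin{equation}\label{eq:sparse}
 \sN_\delta(T)=O(T^\epsilon)\qquad\text{as }T\to\infty.
\end{equation}
If $F=F'$ is a point observable, there is $C<\infty$ such that
\begin{equation}\label{eq:sparse-quant}
 \sN_\delta(T)\le\exp(C\delta^{-15})\,T^{\delta}\qquad\text{for all }0<\delta<1,\ T\ge1.
\end{equation}
\end{theorem}

Decorrelation in space gives only $\sN_\delta(T)=O(T)$, which would be compatible with a conserved local observable. Already the bound $o(T)$ yields the following.

\begin{corollary}\label{cor:ergodic}
Every $\mu_{\beta,v}$ is weakly mixing, and hence ergodic. In particular, the conjecture of McKean and Vaninsky on the line holds for the potentials above.
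\end{corollary}

We do not prove that $\mathcal N_\beta$ is empty, or that $0\notin\mathcal N_\beta$. At a prescribed velocity, such as $v=0$, we obtain mixing only outside the sparse set of times allowed by \eqref{eq:sparse}. The argument does not apply on the circle, or to the two-dimensional equation of \cite{Hey}.

The proof starts from Lorentz symmetry. A boost of rapidity $1/T$ hardly moves an observable at time $0$, but displaces an observable at time $T$ by a distance of order one. If the law of the solution were almost unchanged by the boost, this would force correlations at time $T$ to spread out in space. The difficulty is that a boost heats the waves travelling in one direction and cools the others, at all frequencies, so the boosted law is singular to the original on every open set.

We show that, for observables involving boundedly many points, each of the two temperatures nevertheless acts like the parameter of an exponential family (Proposition~\ref{prop:temperature}). The resulting convexity inequality is then applied to $p$ independent copies of the field. The fluctuations of the log-likelihood grow like $\sqrt p$, whereas the effect of the boost on a spectrally localised product grows like $p$. This bounds a high moment of the correlation function (Proposition~\ref{prop:moment}).

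\subsection{Literature Review and Discussion}

\topic{Gibbs Dynamics for Wave Equations}
Invariance in one dimension is due to Friedlander \cite{Fri}, Zhidkov \cite{Zhi} and McKean--Vaninsky \cite{MV}; see Bourgain \cite{Bou} for the Schr\"odinger equation, and \cite{OT,BDNY} for renormalised wave equations in dimensions two and three. Our concern with the highest frequencies is motivated by \cite[Theorem~1.2]{Hey}, where a perturbation of these modes leaves the static rate function intact but alters the dynamical one.

\topic{Ergodic Properties in Infinite Volume}
The results known to us for isolated wave and dispersive equations use solvability. Linear hyperbolic equations are treated in \cite{DK}. McKean \cite{McK} proved ergodicity for sinh-Gordon using its integrability. Zhang--Liu \cite{ZL} recently used the Lax operator to prove mixing of white noise under KdV, as conjectured in \cite{KMV}.

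\topic{Boosts and Space-Time Rays}
Relating time translations to space translations through a boost is an instance of the Mautner phenomenon \cite{Mau}. For quantum systems, this idea was used by Narnhofer--Thirring \cite{NT} and J\"akel--Narnhofer--Wreszinski \cite{JNW}. Ampelogiannis--Doyon \cite{AD} deduce from spatial clustering that averages converge along almost every ray. Theorem~\ref{thm:mixing} requires no averaging, and Theorem~\ref{thm:sparse} applies to every timelike ray.

\topic{Characteristic Data and Heat Baths}
Random data on characteristics appear in \cite{McK}, and in the work of Brze\'zniak--Jendrej \cite{BJ} on wave maps. The corner-flipping induction in Proposition~\ref{prop:field} is the usual proof of the Burke property in stationary growth models \cite{BCS}. In characteristic time, \eqref{eq:nlw} resembles a wave equation coupled to a heat bath, as in \cite{RT}, except that the noise comes from the initial data.

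\topic{Fourier Decay outside Sparse Sets}
The passage from Theorem~\ref{thm:sparse} to Theorem~\ref{thm:mixing} is a covering argument in the manner of Erd\H os and Kahane, see \cite{PSS}. Fourier decay outside a sparse set, and its relation to the flattening of convolution powers, are studied for fractal measures in \cite{Tsu,Kha}. Here the flattening comes from Girsanov's theorem, and no additive combinatorics is needed.

\section{Preliminaries}

\subsection{Preliminaries on the Gibbs Measure}
For $\lambda>0$, let $\psi_\lambda>0$ be the normalised ground state of $H_\lambda=-\frac12\partial_q^2+\lambda V$, with eigenvalue $E_\lambda$. The function $g_\lambda=\psi_\lambda'/\psi_\lambda$ satisfies
\begin{equation}\label{eq:riccati}
 g_\lambda'+g_\lambda^2=2(\lambda V-E_\lambda).
\end{equation}
Let $Q^\lambda$ be the stationary, reversible diffusion $dQ=g_\lambda(Q)\,dy+dW$, with marginal density $\psi_\lambda^2$. By the Feynman--Kac formula, its law on $[0,B]$ is
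\begin{equation}\label{eq:nu}
 \nu(d\phi)=\psi_\lambda(\phi(0))\,\psi_\lambda(\phi(B))\exp\Big(-\int_0^B(\lambda V(\phi)-E_\lambda)\Big)\,\cW(d\phi),
\end{equation}
where $\cW$ is Wiener measure with Lebesgue-distributed starting point. Completing the square in \eqref{eq:formal} leads to the definition of $\mu_{\beta,v}$ as the law of
\begin{equation}\label{eq:gibbs}
 u(0,x)=Q(y),\qquad \int_0^x\partial_tu(0,\cdot)=-v\big(Q(y)-Q(0)\big)+\sqrt{1-v^2}\,\widetilde W(y),
\end{equation}
where $y=x/(\beta\sqrt{1-v^2})$, $Q=Q^{\beta^2}$, and $\widetilde W$ is an independent two-sided Brownian motion. Increments of circle-valued functions refer to a continuous lift.

All stochastic calculus below is done for periodic potentials. If $V$ is confining, take smooth cutoffs $0\le\zeta_N\le1$ with uniformly bounded first and second derivatives, equal to $1$ for $|q|\le N-2$ and to $0$ for $|q|\ge N-1$. Define a potential on the circle $[-N,N)$ by
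\[
 V_N=\zeta_NV+(1-\zeta_N)\max_{[-N,N]}V.
\]
Then $V_N\ge V$ and $V_N+|V_N'|+|V_N''|\le Ce^{C|q|}$ on $[-N,N)$, uniformly in $N$.

\begin{lemma}[Ground State Estimates]\label{lem:ground}
Uniformly for $\lambda,\lambda'$ in a compact subset of $(0,\infty)$, the spectral gap of $H_\lambda$ is bounded below, and
\begin{gather}
 \int\big(V^2+|V'|^2+|V''|^2+g_\lambda^2\big)\psi_\lambda^2\le C,\label{eq:moments}\\
 \|\psi_\lambda-\psi_{\lambda'}\|_{L^2}^2+\int(g_\lambda-g_{\lambda'})^2\psi_\lambda^2\le C|\lambda-\lambda'|^2.\label{eq:lipschitz}
\end{gather}
If $V$ is confining, the same bounds hold for $V_N$, uniformly in large $N$. The diffusions for $V_N$ converge to $Q^\lambda$ in total variation on bounded intervals.
\end{lemma}

\begin{proof}
For a fixed potential the gap is positive and continuous in $\lambda$. Let $N\to\infty$ and $\lambda_N\to\lambda$. By the min--max principle with compactly supported test functions, the first two eigenvalues for $\lambda_NV_N$ have upper limits no greater than those for $\lambda V$. The eigenfunctions are therefore bounded in $H^1(-N,N)$, and they are tight since $V_N\ge V$. Along subsequences they converge in $L^2$ to orthonormal eigenfunctions of $H_\lambda$. Hence both eigenvalues and the ground state converge. This gives the uniform gap and, by \eqref{eq:nu} and Scheff\'e's lemma, the convergence in total variation.

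Testing the eigenvalue equation with $e^{2k|q|}\psi_\lambda$, with the weight truncated in the case of the line, gives
\[
 \int\big(\lambda V-E_\lambda-\tfrac12k^2\big)e^{2k|q|}\psi_\lambda^2\le0,
\]
and likewise for $V_N$. All exponential moments of $\psi_\lambda^2$ are thus uniformly bounded. Together with $\int g_\lambda^2\psi_\lambda^2\le2E_\lambda$, this proves \eqref{eq:moments}.

The variational principle gives $|E_\lambda-E_{\lambda'}|\le C|\lambda-\lambda'|$, so
\[
 (H_{\lambda'}-E_{\lambda'})\psi_\lambda=\big((\lambda'-\lambda)V+E_\lambda-E_{\lambda'}\big)\psi_\lambda
\]
has norm $O(|\lambda-\lambda'|)$. By the gap, so does the component of $\psi_\lambda$ orthogonal to $\psi_{\lambda'}$. Now \eqref{eq:lipschitz} follows from positivity of the ground states and the identity
$\frac12\int(g_\lambda-g_{\lambda'})^2\psi_\lambda^2=\langle\psi_\lambda,(H_{\lambda'}-E_{\lambda'})\psi_\lambda\rangle$.
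\end{proof}

\subsection{Preliminaries on NLW}
Until Section~\ref{sec:final} we use the null coordinates $z=(a,b)$, defined by $t=a+b$ and $x=a-b$. Equation \eqref{eq:nlw} becomes $\partial_a\partial_bu=-V'(u)$. A continuous function solves it on $[0,A]\times[0,B]$ if and only if
\begin{equation}\label{eq:goursat}
 u(a,b)=u(a,0)+u(0,b)-u(0,0)-\int_0^a\!\!\int_0^bV'(u).
\end{equation}
By Gronwall's inequality, a continuous solution on a rectangle is determined by its values on the left and lower sides. If $V$ is periodic, Picard iteration gives a solution for all continuous data. A solution on $\R^2$ is likewise determined by its Cauchy data, through d'Alembert's formula. We may therefore identify the flow with time translation of solutions.

A \emph{staircase} is a path made of finitely many segments parallel to the axes, along which $a$ increases or $b$ decreases. It is parametrised by length. The causal cone is $\cK=\{ab\ge0\}$.

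\section{Dynamics along Characteristics}

Let $V$ be periodic. We absorb $\lambda$ into $V$ and drop the subscript. We view $\phi_a=u(a,\cdot)|_{[0,B]}$ as a Markov process in $a$, with values in $C([0,B])$ modulo the period. Let $\mathscr C$ be the algebra of bounded real functions on this space with bounded Fr\'echet derivatives of all orders; it is dense in $L^2(\nu)$. Write $\nabla_h$ for the derivative in the direction $h$, and $D=\nabla_1$. Set
\begin{gather*}
 g_0=g(\phi(0)),\qquad g_B=g(\phi(B)),\qquad Y=\int_0^BV'(\phi),\\
 h_+(b)=g_0-\int_0^bV'(\phi),\qquad h_-(b)=g_B-\int_b^BV'(\phi),\\
 \cS=\tfrac12D^2+\tfrac12(g_0+g_B-Y)D,\qquad \cA=\tfrac12(\nabla_{h_+}-\nabla_{h_-}).
\end{gather*}
The reflection $b\mapsto B-b$ preserves $\nu$ and $\cS$. It exchanges $h_+$ and $h_-$, and so changes the sign of $\cA$.

\begin{lemma}\label{lem:ibp}
For $F,G\in\mathscr C$ we have, in $L^2(\nu)$,
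\[
 \langle F,\cS G\rangle=-\tfrac12\langle DF,DG\rangle,\qquad \langle F,\cA G\rangle=-\langle\cA F,G\rangle.
\]
\end{lemma}

\begin{proof}
Let $\rho=d\nu/d\cW$. The first identity holds because $\cW$ is invariant under constant shifts and $D\log\rho=g_0+g_B-Y$.

The direction $h_+$ is adapted, with derivative $-V'(\phi)$. Integrating by parts in the starting point and in the Brownian increments gives $\int\nabla_{h_+}F\,d\nu=-\int F\,\Xi\,d\nu$, where
\[
 \Xi=g'(\phi(0))+\int_0^BV'(\phi)\,d\phi+\nabla_{h_+}\log\rho .
\]
Here $\nabla_{h_+}\log\rho=g_0^2+g_B(g_0-Y)-g_0Y+\frac12Y^2$. By It\^o's formula and \eqref{eq:riccati},
\[
 \Xi=V(\phi(0))+V(\phi(B))-2E-\frac12\int_0^BV''(\phi)+g_0g_B-(g_0+g_B)Y+\frac12Y^2.
\]
This expression is invariant under reflection, so the same formula holds for $h_-$. Hence $\int\cA F\,d\nu=0$ for all $F\in\mathscr C$, and we apply this to the product $FG$.
\end{proof}

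For $\kappa>0$, the operator $\cA+\kappa\cS$ generates the process
\begin{equation}\label{eq:sde}
\begin{aligned}
 d\phi_a(b)&=dX_a-\Big(\int_0^bV'(\phi_a)\Big)da,\\
 dX_a&=\Big(g_0+\frac{\kappa-1}2(g_0+g_B-Y)\Big)da+\sqrt\kappa\,dW_a,\qquad X_a=\phi_a(0).
\end{aligned}
\end{equation}
For every $\kappa$, the field $\phi_a(b)$ solves \eqref{eq:goursat} exactly; only the law of the data changes. Let $P^\kappa_a$ be the semigroup. The path laws for different $\kappa$ are mutually singular, but the semigroups are close, uniformly in $a$ and $B$.

\begin{proposition}[Change of Noise Strength]\label{prop:noise}
The measure $\nu$ is invariant under $P_a^\kappa$, and the adjoint $\widehat P_a^\kappa$ is the conjugate of $P_a^\kappa$ by reflection. Moreover,
\begin{equation}\label{eq:noise}
 \|P_a^\kappa-P_a^1\|_{L^2(\nu)\to L^2(\nu)}\le\frac{|\kappa-1|}{2\sqrt\kappa}.
\end{equation}
\end{proposition}

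\begin{proof}
The noise in \eqref{eq:sde} is additive, and the drift has bounded derivatives of all orders. Thus $P^\kappa_a$ preserves $\mathscr C$, with bounds locally uniform in $a$, and $\partial_aP_a^\kappa F=(\cA+\kappa\cS)P_a^\kappa F$ for $F\in\mathscr C$. The reflected semigroup has generator $-\cA+\kappa\cS$. By Lemma~\ref{lem:ibp}, its value on $F$ at time $a-s$ has an inner product with $P_s^\kappa G$ which is constant in $s$. This identifies the adjoint, and taking $F=1$ gives invariance.

The same lemma gives $\frac d{ds}\|P_s^\kappa G\|^2=-\kappa\|DP_s^\kappa G\|^2$. Hence
\[
 \int_0^\infty\|DP_s^\kappa G\|^2ds\le\kappa^{-1}\|G\|^2,
\]
and similarly for the adjoint. Finally, differentiating $\langle\widehat P^1_{a-s}F,P_s^\kappa G\rangle$ in $s$ yields
\[
 \langle F,(P_a^\kappa-P_a^1)G\rangle=-\frac{\kappa-1}2\int_0^a\langle D\widehat P^1_{a-s}F,DP_s^\kappa G\rangle\,ds,
\]
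and \eqref{eq:noise} follows from the Cauchy--Schwarz inequality.
\end{proof}

We now return to potentials of either type, and identify the equilibrium solution.

\begin{proposition}[Law of the Equilibrium Solution]\label{prop:field}
For each $\lambda>0$ there is a continuous random solution $U^\lambda$ of $\partial_a\partial_bU=-\lambda V'(U)$ on $\R^2$ whose restriction to every staircase has the law of $Q^\lambda$. Its law is invariant under translations and under exchange of $a$ and $b$. If $V$ is confining, its law on each rectangle is the limit in total variation of those for $V_N$.

Moreover, the field
\begin{equation}\label{eq:scaling}
 u(a,b)=U^{\alpha\gamma}\Big(\frac a\alpha,\frac b\gamma\Big),\qquad \alpha=\beta\sqrt{\frac{1+v}{1-v}},\quad\gamma=\beta\sqrt{\frac{1-v}{1+v}},
\end{equation}
solves \eqref{eq:nlw}, with Cauchy data of law $\mu_{\beta,v}$.
\end{proposition}

\begin{proof}
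We treat periodic potentials first.

\step{1. Periodic Potentials}
Run $Q^\lambda$ along the staircase from $(0,B)$ through $(0,0)$ to $(A,0)$, and solve the equation in the rectangle. By reversibility and the Markov property, the result is the stationary process \eqref{eq:sde} for $\lambda V$ with $\kappa=1$. The description of the adjoint shows that its law is invariant under $(a,b)\mapsto(A-a,B-b)$. Its restriction to the staircase through the opposite corner $(A,B)$ therefore also has the law of $Q^\lambda$.

The two staircases have the same endpoints. Hence the map which flips the corner preserves the law of each bridge of $Q^\lambda$. By the Markov property, flipping a corner within a longer staircase preserves the law of the whole path. Every staircase from $(0,B)$ to $(A,0)$ is reached by finitely many flips, and so has the required law.

In particular, the law on a subrectangle depends only on its side lengths. These laws are consistent, and define a translation-invariant field on $\R^2$. Symmetry in $a,b$ follows from reversibility.

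\step{2. Confining Potentials}
Let $U_N$ be the field for $V_N$ on a fixed rectangle, lifted so that the corner value lies in $[-N,N)$. By \eqref{eq:goursat}, $\sup|U_N|$ is at most three times the supremum of the data, plus $\lambda\iint|V_N'(U_N)|$. The last term has bounded expectation by \eqref{eq:moments}. Thus, with probability tending to one, $|U_N|<N-2$, and then $U_N$ solves the equation for $V$.

The data converge in total variation. It follows that the solution for $V$ exists almost surely and is the limit of $U_N$ in total variation. The conclusions of Step~1 pass to the limit.

\step{3. Cauchy Data}
Write $u=\varphi(a)+\chi(b)+I$, where $I$ is the $C^1$ Duhamel term, which vanishes together with its gradient on $\{t=0\}$. Up to a constant, $\int_0^x\partial_tu(0,\cdot)=\varphi(x/2)-\chi(-x/2)$.

Approximate a segment of $\{t=0\}$ by a staircase with steps of length $\delta$. Along it, $u$ is a copy $Q$ of $Q^{\beta^2}$, run for time $\delta/\alpha$ on each $a$-step and $\delta/\gamma$ on each $b$-step. In the limit, its clock is
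\[
 y=\frac x{2\alpha}+\frac x{2\gamma}=\frac x{\beta\sqrt{1-v^2}}.
\]
Let $\varsigma_\delta(y)$ equal $1$ on $a$-steps and $-1$ on $b$-steps. Then the integrated velocity is the limit of $\int\varsigma_\delta\,dQ$ as $\delta\to0$.

We have the weak limits $\varsigma_\delta+v\rightharpoonup0$ and $(\varsigma_\delta+v)^2\rightharpoonup1-v^2$. The drift part of $\int(\varsigma_\delta+v)\,dQ$ therefore tends to zero. Its Brownian part converges in law, jointly with the noise and the initial value of $Q$, to $\sqrt{1-v^2}$ times an independent Brownian motion. This is \eqref{eq:gibbs}.
\end{proof}

From now on we index the states by $\theta=(\alpha,\gamma)\in(0,\infty)^2$, and write $\PP_\theta,\E_\theta$. Call an observable $f$ \emph{elementary} if it is a finite sum of finite products $\prod_jh_j(u(z_j))$, with $h_j$ complex-valued, bounded and Lipschitz. Such observables are dense in $L^2(\PP_\theta)$.

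For an elementary $f$, write $\sC_\theta(z)$ for the covariance of $f_z$ and $f$. Locally uniformly in $\theta$,
\begin{align}
 \E_\theta\big[1\wedge|u(z)-u(z')|^2\big]&\le C|z-z'|,\label{eq:continuity}\\
 |\sC_\theta(a,b)|&\le Ce^{-c(|a|+|b|)}\qquad\text{if }ab\le0\text{ and }|a|,|b|\ge r_0,\label{eq:cluster}
\end{align}
where $r_0$ is the side of a square containing all the points $z_j$. In particular, $r_0=0$ for a point observable. For \eqref{eq:continuity}, join $z$ to $z'$ by two characteristic segments and use \eqref{eq:moments}. For \eqref{eq:cluster}, one staircase contains the left and lower sides of both squares. Then $f_z$ and $f$ are functions of separated pieces of one diffusion, and the spectral gap applies.

\section{Change of Temperature}

\begin{proposition}[Approximate Exponential Family]\label{prop:temperature}
Let $\theta=(\alpha,\gamma)$ range over a compact set, and let $L\ge1$ and $0<\eta\le1/(2L)$. Put $\theta_0=\theta$ and $\theta_\pm=((1\pm\eta)\alpha,\gamma)$.

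There is a probability space carrying a measurable field $(u(z))_{z\in[-3L,3L]^2}$, and measures $\MM_0,\MM_+,\MM_-$ on it, of mass at most one, whose densities satisfy
\begin{equation}\label{eq:domination}
 m_0\le e^{C\eta^2L^2}\sqrt{m_+m_-}.
\end{equation}
For all $k\ge1$, all $z_1,\dots,z_k$ in the square and all Borel $h_l$ with $|h_l|\le1$,
\begin{equation}\label{eq:approx}
 \bigg|\int\prod_{l=1}^kh_l(u(z_l))\,d\MM_j-\E_{\theta_j}\prod_{l=1}^kh_l(u(z_l))\bigg|\le CkL^{-1/2},\qquad j\in\{0,+,-\}.
\end{equation}
The same holds with $\theta_\pm=(\alpha,(1\pm\eta)\gamma)$.
\end{proposition}

\begin{proof}
The last assertion follows from the others by symmetry. It suffices to treat periodic potentials, with constants depending only on those of Lemma~\ref{lem:ground}. Indeed, for confining $V$ we may then use the measures for $V_N$, with $N$ so large that the three equilibrium laws on the square are within $L^{-1/2}$ of their limits.

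By \eqref{eq:scaling}, we may translate, rescale the coordinates and absorb $\alpha\gamma$ into $V$. Then $\theta=(1,1)$, and the square becomes $[0,A]\times[0,B]$ with $A,B\le CL$. Let $\PP$ be the law of $U^1$ there. Under $\PP$, the process $X_a=u(a,0)$ satisfies $dX=g_1(X)\,da+dW$. Put $Y_a=\int_0^BV'(u(a,b))\,db$, and define probability measures $\MM_\pm=m_\pm\PP$ by
\begin{equation}\label{eq:girsanov}
 m_\pm=\exp\Big(\mp\frac\eta2\int_0^AY\,dW-\frac{\eta^2}8\int_0^AY^2\,da\Big).
\end{equation}

\step{1. The Measures $\MM_\pm$}
Let $\tau=1\pm\eta$. Take the stationary process \eqref{eq:sde} for the potential $\tau V$, evaluated at time $a/\tau$. For every $\kappa$, the resulting field solves \eqref{eq:goursat} with potential $V$. For $\kappa=1$ its law is $\PP_{\theta_\pm}$. Let $\mathbb I$ be its law for $\kappa=\tau$.

Order the points $z_l$ by their first coordinate. The expectation of the product in \eqref{eq:approx} is then a matrix element of $k$ multiplication operators and $k-1$ semigroup operators, all contractions on $L^2(\nu)$. By \eqref{eq:noise}, the expectations under $\mathbb I$ and $\PP_{\theta_\pm}$ differ by at most $k\eta$.

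Under $\mathbb I$, the process $X$ has unit diffusion coefficient and drift
\[
 g_\tau(X)+\frac{\tau-1}{2\tau}\big(g_\tau(u(a,B))-g_\tau(X)\big)\mp\frac\eta2Y.
\]
Under $\MM_\pm$ its drift is $g_1(X)\mp\frac\eta2Y$, so the large term $Y$ cancels in the difference. The drifts of $u(0,\cdot)$ are $g_\tau$ and $g_1$ respectively.

Condition on $u(0,0)$. By Girsanov's theorem, stationarity of $\mathbb I$ and Lemma~\ref{lem:ground}, the mean conditional relative entropy of $\mathbb I$ with respect to $\MM_\pm$ is at most $C\eta^2(A+B)$. The two laws of $u(0,0)$ differ by $O(\eta)$ in total variation. Pinsker's inequality gives $\|\mathbb I-\MM_\pm\|_{\rm TV}\le C\eta\sqrt L$, which proves \eqref{eq:approx} for $j=\pm$.

\step{2. The Measure $\MM_0$}
Apply It\^o's formula to $\int_0^BV(u(a,b))\,db$ under $\PP$. Since $\int_0^BV'(u)\int_0^bV'(u)=\frac12Y^2$, we obtain
\begin{equation}\label{eq:energy}
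 \int_0^AY^2\,da=\int_0^A\!\!\int_0^BV''(u)+2\int_0^AY\,dX-2\int_0^B\big(V(u(A,b))-V(u(0,b))\big)\,db.
\end{equation}
Taking expectations gives $\E Y^2=B\,\E V''(X)+2\E[Yg_1(X)]$, whence $\E Y^2\le CL$. The last two terms of \eqref{eq:energy} are therefore $O(L^{3/2})$ in $L^1(\PP)$.

By the spectral gap, $\int_0^BV''(u(a,b))\,db$ has variance $O(L)$ for each $a$. The first term on the right is thus also within $O(L^{3/2})$ of its mean in $L^1(\PP)$, and this mean is $O(L^2)$. For a large constant $C_0$, the event
\[
 \Omega_0=\Big\{\int_0^AY^2\,da\le C_0L^2\Big\}
\]
consequently has probability at least $1-CL^{-1/2}$. Take $m_0=\mathbf 1_{\Omega_0}$. Then \eqref{eq:approx} holds for $j=0$, and \eqref{eq:domination} follows from \eqref{eq:girsanov}.
\end{proof}

\section{Proof of Theorem~\ref{thm:sparse}}

Fix a state $\theta_*=(\alpha_*,\gamma_*)$ and an elementary observable $f$ with $|f|\le1$. Constants $C$ may depend on $V$, $\theta_*$ and $f$. By Bochner's theorem,
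\[
 \sC_\theta(z)=\int_{\R^2}e^{i\xi\cdot z}\,\sigma_\theta(d\xi),
\]
where $\sigma_\theta$ is a positive measure of mass at most one. For $\xi=(\xi^a,\xi^b)$, put
\[
 \ell_\xi(a,b)=\xi^aa-\xi^bb.
\]
This is the rate at which a boost changes the phase $\xi\cdot z$.

Fix $\omega\in C_c^\infty((-1,1)^2)$ with $\omega\ge0$ and $\sum_{k\in\Z^2}\omega(\cdot-k)^2=1$. For a large integer $n$, set
\[
 r=n^{-2},\qquad p=n^4,\qquad \omega_\xi=\omega\Big(\frac{\cdot-\xi}r\Big),\qquad R_{\xi,\theta}(z)=\int e^{i\xi'\cdot z}\,\omega_\xi(\xi')^2\,\sigma_\theta(d\xi').
\]
Note that $|R_{\xi,\theta}|\le1$. We write $O_n(1)$ for any quantity of modulus at most $\exp(Cn^5)$.

\subsection{Main Estimate}
We use two frequency windows, because the phase of a single window may be stationary in one causal direction.

\begin{proposition}[High Moments of Correlations]\label{prop:moment}
Let $n$ be sufficiently large. Suppose that $n^{-1}\le|\xi_1|,|\xi_2|\le n$ and
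\begin{equation}\label{eq:transverse}
 |\ell_{\xi_1}(z)|+|\ell_{\xi_2}(z)|\ge|z|/n\qquad\text{for all }z\in\cK.
\end{equation}
Then, for all $L\ge1$,
\[
 \int_{[-L,L]^2}|R_{\xi_1,\theta_*}R_{\xi_2,\theta_*}|^{2p}\,dz\le e^{Cn^5}L^{C/n}.
\]
\end{proposition}

We first record three facts used in the proof. For $i=1,2$, define Schwartz functions $\chi_i$ by $\int\chi_i(y)e^{i\xi\cdot y}dy=\omega_{\xi_i}(\xi)$. They satisfy $\int\chi_i=0$, $\int|\chi_i|\le C$ and $\int|y||\chi_i|\le C/r$. The observables $f^i=\int\chi_i(y)f_y\,dy$ are centred in every state, and
\begin{equation}\label{eq:filtered}
 R_{\xi_i,\theta}(z-z')=\E_\theta\big[f^i_z\,\overline{f^i_{z'}}\big].
\end{equation}

Next, \eqref{eq:cluster} gives $\operatorname{dist}(z,\cK)|\sC_\theta(z)|\le C$. Since the distance is Lipschitz, \eqref{eq:filtered} implies
\begin{equation}\label{eq:offcone}
 \operatorname{dist}(z,\cK)\,|R_{\xi_i,\theta}(z)|\le C/r.
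\end{equation}

Finally, if complex numbers satisfy $|x-y|\le CL^{-1/2}$, then
\begin{equation}\label{eq:power}
 |x^p-y^p|\le n^{-6}|y|^p+O_n(1)L^{-2}.
\end{equation}
The first term suffices when $|x-y|\le n^{-6}|y|/(2p)$. Otherwise $|x|,|y|\le Cn^{10}L^{-1/2}$, and the second suffices because $p\ge4$.

\begin{proof}[Proof of Proposition~\ref{prop:moment}]
Let
\[
 \Delta_L(a,b)=\Big(1-\frac{|a|}L\Big)_+\Big(1-\frac{|b|}L\Big)_+,
\]
which is a positive definite function. Write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2(\Delta_L^2\,dz)$, and put
\[
 G_\theta=(R_{\xi_1,\theta}R_{\xi_2,\theta})^p,\qquad S_\theta(L)=\|G_\theta\|^2\le L^2.
\]
We will show that a weighted supremum of $S_\theta(L)$ over $\theta$ grows very little when $L$ is doubled.

\step{1. Choice of the State}
Define
\[
 d(\theta)=\Big(1-\max\Big\{\Big|\log\frac\alpha{\alpha_*}\Big|,\Big|\log\frac\gamma{\gamma_*}\Big|\Big\}\Big)_+,\qquad
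 \rho(L)=\sup_\theta d(\theta)^4S_\theta(L).
\]
It suffices to prove that
\begin{equation}\label{eq:recursion}
 \rho(L)\le(1+C/n)\,\rho(L/2)+O_n(1)\qquad\text{for }L\ge n^{12}.
\end{equation}
Indeed, $\rho(L)\le n^{24}$ for smaller $L$, so iteration gives $\rho(L)\le e^{Cn^5}L^{C/n}$. The proposition follows since $d(\theta_*)=1$ and $\Delta_{2L}^2\ge\frac1{16}$ on $[-L,L]^2$.

Fix $L\ge n^{12}$, and choose $\theta=(\alpha,\gamma)$ with $\rho(L)\le(1+n^{-6})d(\theta)^4S_\theta(L)$. If $d(\theta)\le L^{-1/2}$, then $\rho(L)\le2$ and \eqref{eq:recursion} holds. Assume otherwise, and set
\[
 S=S_\theta(L),\qquad \eta=\frac1{10\,npL}.
\]
Let $\tilde\theta$ be any of the four states obtained by multiplying one coordinate of $\theta$ by $1\pm\eta$. Then $|d(\tilde\theta)-d(\theta)|\le L^{-1}\le n^{-6}d(\theta)$. The choice of $\theta$ therefore gives
\begin{equation}\label{eq:nearmax}
 \|G_{\tilde\theta}\|^2\le(1+Cn^{-6})S.
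\end{equation}

\step{2. Convexity in the Temperature}
Take $\theta_j$ and $\MM_j$ from Proposition~\ref{prop:temperature}. Let $\tilde f^i$ be defined like $f^i$, with the integral restricted to $|y|\le L$. This changes $f^i$ by at most $C/(rL)\le CL^{-1/2}$. For $z\in[0,L]^2$, the observable $\tilde f^i_z$ depends only on the field in $[-3L,3L]^2$. By \eqref{eq:approx} and \eqref{eq:filtered},
\[
 \int\tilde f^i_z\,\overline{\tilde f^i_{z'}}\,d\MM_j=R_{\xi_i,\theta_j}(z-z')+O(L^{-1/2}),\qquad z,z'\in[0,L]^2.
\]
On the product of $2p$ copies of the space, define
\[
 \Psi_z=\prod_{l=1}^p\tilde f^1_z(u_l)\,\tilde f^2_z(u_{p+l}),\qquad
 K_j(z,z')=\int\Psi_z\overline{\Psi_{z'}}\,d\MM_j^{\otimes2p}.
\]
Then \eqref{eq:power} gives
\begin{equation}\label{eq:kernel}
 |K_j(z,z')-G_{\theta_j}(z-z')|\le n^{-6}|G_{\theta_j}(z-z')|+O_n(1)L^{-2}.
\end{equation}

We have $p\eta^2L^2\le n^{-6}$. Taking tensor powers in \eqref{eq:domination}, and then bounding the geometric mean by the arithmetic mean, yields
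\[
 \MM_0^{\otimes2p}\le\tfrac12e^{Cn^{-6}}\big(\MM_+^{\otimes2p}+\MM_-^{\otimes2p}\big).
\]
Apply this to the nonnegative function $L^{-2}\big|\int_{[0,L]^2}e^{i\xi\cdot z}\Psi_z\,dz\big|^2$. The function $\Delta_L\overline{G_\theta}$ is positive definite, so it is the Fourier transform of a positive measure. Integrating in $\xi$ against that measure, we find that the nonnegative numbers
\[
 J_j=L^{-2}\int_{[0,L]^2}\int_{[0,L]^2}(\Delta_L\overline{G_\theta})(z-z')\,K_j(z,z')\,dz\,dz'
\]
satisfy $2J_0\le e^{Cn^{-6}}(J_++J_-)$.

For any $h$ we have $L^{-2}\iint h(z-z')\,dz\,dz'=\int\Delta_Lh$. Thus \eqref{eq:kernel} and \eqref{eq:nearmax} show that $|J_j-\langle G_{\theta_j},G_\theta\rangle|\le Cn^{-6}S+O_n(1)$. Hence
\[
 2S\le\operatorname{Re}\langle G_{\theta_+}+G_{\theta_-},G_\theta\rangle+Cn^{-6}S+O_n(1).
\]
Expanding the squares and using \eqref{eq:nearmax} again,
\[
 \|G_{\theta_+}-G_\theta\|^2+\|G_{\theta_-}-G_\theta\|^2\le Cn^{-6}S+O_n(1).
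\]
The argument applies to either coordinate of $\theta$. For $\theta'=((1+\eta)\alpha,\gamma)$ and $\theta''=(\alpha,(1+\eta)\gamma)$, we conclude that
\begin{equation}\label{eq:stable}
 \|G_{\theta'}-G_\theta\|+\|G_{\theta''}-G_\theta\|\le Cn^{-3}\sqrt S+O_n(1).
\end{equation}

\step{3. The Boost}
Let $\Lambda(a,b)=((1+\eta)a,\,b/(1+\eta))$. By \eqref{eq:scaling}, if $u$ has law $\PP_{\theta'}$, then $u\circ\Lambda$ has law $\PP_{\theta''}$. The observables $f_{z+y}(u\circ\Lambda)$ and $f_{\Lambda z+y}(u)$ evaluate $u$ at points which differ by at most $C\eta(1+|y|)$. By \eqref{eq:continuity} and \eqref{eq:filtered},
\[
 |R_{\xi_i,\theta''}(z)-R_{\xi_i,\theta'}(\Lambda z)|\le C\sqrt{\eta/r}\le CL^{-1/2}.
\]
Write $G=G_{\theta'}$. Then \eqref{eq:power}, \eqref{eq:nearmax} and \eqref{eq:stable} give
\begin{equation}\label{eq:boost}
 \|G\circ\Lambda-G\|\le Cn^{-3}\sqrt S+O_n(1).
\end{equation}

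We now compute the left side. Put $\zeta=\xi_1+\xi_2$ and $\widetilde G(z)=e^{-ip\zeta\cdot z}G(z)$, so that
\begin{equation}\label{eq:split}
 G(\Lambda z)-G(z)=\big(e^{ip\zeta\cdot(\Lambda z-z)}-1\big)G(z)+e^{ip\zeta\cdot\Lambda z}\big(\widetilde G(\Lambda z)-\widetilde G(z)\big).
\end{equation}
The spectrum of $\widetilde G$ lies in the ball of radius $3pr$. Hence $\widetilde G=\widetilde G*k_{pr}$ for a fixed Schwartz function $k$, where $k_s=s^2k(s\,\cdot)$. On $[-L,L]^2$ we have $pr|\Lambda z-z|\le n^{-3}$. The second term of \eqref{eq:split} is therefore at most $n^{-3}(|G|*k^*_{pr})(z)$ in modulus, where $k^*(z)=\sup_{|y|\le1}|\nabla k(z+y)|$.

Since $\Delta_L(z)^2\le2\Delta_L(z-y)^2+C|y|^2/L^2$ and $|G|\le1$, we have $\|G(\cdot-y)\|^2\le2\|G\|^2+C|y|^2$. By Minkowski's inequality, the second term of \eqref{eq:split} has norm at most $Cn^{-3}\sqrt S+C$.

On $[-L,L]^2$, the phase in the first term has modulus at most one, and
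\[
 p\zeta\cdot(\Lambda z-z)=\frac{\ell_\zeta(z)}{10\,nL}+O(L^{-1}).
\]
Using $|e^{i\varphi}-1|\ge|\varphi|/2$ for $|\varphi|\le1$, we deduce from \eqref{eq:boost} that
\begin{equation}\label{eq:phase}
 \big\|L^{-1}\ell_\zeta\,G\big\|\le Cn^{-2}\sqrt S+O_n(1).
\end{equation}

Steps 2 and 3 may be repeated with $f^2$ replaced by its complex conjugate. This conjugates $R_{\xi_2,\theta}$ in every state, and leaves $|G_\theta|$, and hence the choice of $\theta$, unchanged. Thus \eqref{eq:phase} also holds for $\zeta=\xi_1-\xi_2$.

\step{4. The Recursion}
Applying \eqref{eq:transverse} at the point of $\cK$ nearest to $z$ gives, for all $z\in\R^2$,
\[
 |z|\le n\big(|\ell_{\xi_1+\xi_2}(z)|+|\ell_{\xi_1-\xi_2}(z)|\big)+3n^2\operatorname{dist}(z,\cK).
\]
Multiply by $|G|/L$, and use \eqref{eq:phase} and \eqref{eq:offcone}. Then replace $G$ by $G_\theta$ using \eqref{eq:stable}. The result is
\[
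 \big\|L^{-1}|z|\,G_\theta\big\|\le Cn^{-1}\sqrt S+O_n(1).
\]
Now $\Delta_L^2-\Delta_{L/2}^2\le CL^{-1}|z|\,\Delta_L^2$. This is clear for $|z|\ge L/4$, and follows from the Lipschitz bound elsewhere. By the Cauchy--Schwarz and Young inequalities,
\[
 S_\theta(L)-S_\theta(L/2)\le C\sqrt S\,\big(n^{-1}\sqrt S+O_n(1)\big)\le\frac Cn\,S_\theta(L)+O_n(1).
\]
For large $n$, rearranging and multiplying by $d(\theta)^4$ proves \eqref{eq:recursion}.
\end{proof}

\subsection{From Moments to Level Sets}

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
Approximation of $F,F'$ in $L^2$ approximates $\sC_{F,F'}$ uniformly. By polarisation and normalisation, it suffices to treat $F=F'=f$, with $f$ elementary and $|f|\le1$. We work in the state $\theta_*$ corresponding to $(\beta,v)$, and omit it from the notation. Fix $0<\delta<1$.

\step{1. The Spectral Measure}
Write $\sigma=\sigma^{\rm ax}+\sigma'$, where $\sigma^{\rm ax}$ is the restriction to the two coordinate axes. The Fourier transform of the restriction to $\{\xi^a=0\}$ is the function
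\[
 b\mapsto\lim_{A\to\infty}\frac1A\int_0^A\sC(\pm a,b)\,da,
\]
for either choice of sign. By \eqref{eq:cluster}, it vanishes for $|b|\ge r_0$. In particular $\sigma(\{0\})=0$. The other axis is treated in the same way.

Thus the Fourier transform of $\sigma^{\rm ax}$ is bounded, and vanishes when $|a|,|b|\ge r_0$. This transform, and its convolution with any Schwartz function, tend to zero at infinity in every cone $\{|x|\le v_1|t|\}$ with $v_1<1$. For a point observable, $\sigma^{\rm ax}=0$.

We claim that, for all large integers $m$,
\begin{equation}\label{eq:strips}
 \sigma'\big(|\xi|\ge m\big)\le\frac\delta8,\qquad
 \sup_{e\in\cK,\ |e|=1}\sigma'\Big(|\ell_\xi(e)|\le\frac2m\Big)\le\frac\delta8.
\end{equation}
We have $\ell_\xi(e)=\xi\cdot e^*$, where $(a,b)^*=(a,-b)$. The line $\{\xi\cdot e^*=0\}$ is $\sigma'$-null. Indeed, either it is an axis, or $\sC(se^*)\to0$ as $s\to\infty$ by \eqref{eq:cluster}. The measures of the strips are upper semicontinuous in $e$, so Dini's theorem proves the claim.

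For a point observable, any $m\ge C/\delta$ will do. In this case $|\sC(se^*)|\le Ce^{-c|s|}$, so $\xi\cdot e^*$ has a uniformly bounded density under $\sigma$. Also $\sC(0)-\operatorname{Re}\sC(z)\le C|z|$ by \eqref{eq:continuity}, whence $\sigma(|\xi|\ge m)\le C/m$.

\step{2. Choice of Two Windows}
Take a large $m\ge1/\delta$ satisfying \eqref{eq:strips}, and set $n=6m^3$. Let $\Xi$ be the set of $\xi\in r\Z^2$ with $1/m\le|\xi|\le2m$, and let $M=|\Xi|\le Cn^5$. Each $\omega_\xi$ is supported within distance $1/m$ of $\xi$, so \eqref{eq:strips} gives
\[
 \int\Big(1-\sum_{\xi\in\Xi}\omega_\xi^2\Big)d\sigma'\le\frac\delta4.
\]
Define $R'_\xi$ like $R_\xi$, with $\sigma'$ in place of $\sigma$. Fix $v_1\in(v_0,1)$. By Step~1, outside a bounded subset of the cone $\{|x|\le v_1|t|\}$, the axes contribute at most $\delta/8$ to $\sC$, and $|R_\xi-R'_\xi|\le\delta/(8M)$ for all $\xi\in\Xi$. For a point observable these bounds hold on all of $\R^2$.

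Let $z$ be a point where these bounds hold and $|\sC(z)|>\delta$. Then $\sum_{\xi\in\Xi}|R'_\xi(z)|>5\delta/8$. Put $\Xi(z)=\{\xi\in\Xi:|R'_\xi(z)|>\delta/(4M)\}$. It follows that
\[
 \sum_{\xi\in\Xi(z)}\int\omega_\xi^2\,d\sigma'>\frac{3\delta}8.
\]
By \eqref{eq:strips}, for every unit vector $e\in\cK$ there is $\xi\in\Xi(z)$ with $|\ell_\xi(e)|\ge1/m$.

Pick any $\xi_1\in\Xi(z)$, and let $e_0$ minimise $|\ell_{\xi_1}|$ among unit vectors of $\cK$. Then pick $\xi_2\in\Xi(z)$ with $|\ell_{\xi_2}(e_0)|\ge1/m$. For a unit vector $e\in\cK$,
\[
 |\xi_1|\,|e\wedge e_0|\le|\ell_{\xi_1}(e)|+|\ell_{\xi_1}(e_0)|\le2|\ell_{\xi_1}(e)|.
\]
Since $e$ is within $\sqrt2\,|e\wedge e_0|$ of $e_0$ or $-e_0$, we get $|\ell_{\xi_2}(e)|\ge m^{-1}-6m^2|\ell_{\xi_1}(e)|$. This implies \eqref{eq:transverse}. Moreover, $|R_{\xi_1}(z)R_{\xi_2}(z)|\ge(\delta/8M)^2$.

\step{3. Counting}
There are at most $M^2$ pairs $(\xi_1,\xi_2)$. By Proposition~\ref{prop:moment} and Chebyshev's inequality, the points $z\in[-L,L]^2$ considered in Step~2 have area at most
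\begin{equation}\label{eq:area}
 M^2(8M/\delta)^{4p}\,e^{Cn^5}L^{C/n}\le e^{C'n^5}L^{C/n}.
\end{equation}
By \eqref{eq:continuity}, $\sC$ is $\frac12$-H\"older continuous. Every point with $|\sC|>2\delta$ is therefore the centre of a disc of radius $c\delta^2$ on which $|\sC|>\delta$. If the point lies in $\{|x|\le v_0|t|\}$ and far from the origin, the disc lies in the region treated in Step~2. Hence $\sN_{2\delta}(T)$ is at most $C\delta^{-4}$ times \eqref{eq:area} with $L=2T$, plus a constant independent of $T$. Since $n$ may be arbitrarily large, this proves \eqref{eq:sparse}.

For a point observable the additional constant is absent, and we may take $m=\lceil C_1/\delta\rceil$ with $C_1$ large. Then $n^5\le C\delta^{-15}$, and the exponent of $L$ in \eqref{eq:area} is an arbitrarily small multiple of $\delta$. This proves \eqref{eq:sparse-quant}.
\end{proof}

\section{Proof of Theorem~\ref{thm:mixing}}\label{sec:final}

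\begin{proof}[Proof of Theorem~\ref{thm:mixing}]
We return to the coordinates $(t,x)$. By \eqref{eq:scaling}, a Lorentz boost identifies $\PP_{\beta,v}$ with $\PP_{\beta,0}$. It preserves point observables, and carries translation by $(t,0)$ to translation by $(t,-vt)/\sqrt{1-v^2}$. It therefore suffices to study $\sC_{F,F'}(t,-vt)$ under the single measure $\PP_{\beta,0}$.

Fix $F,F'$, $\delta$ and $v_0$. Let $\mathcal B_j$ be the set of $v\in[-v_0,v_0]$ such that $|\sC_{F,F'}(t,-vt)|>\delta$ for some $t\in[2^{j-1},2^j]$. The rays which meet a given unit square at such a time have velocities in an interval of length $C2^{-j}$. Thus $\mathcal B_j$ is covered by $\sN_\delta(2^j)$ such intervals. By \eqref{eq:sparse},
\[
 \sum_j\sN_\delta(2^j)\,2^{-js}<\infty\qquad\text{for every }s>0.
\]
Hence $\limsup_j\mathcal B_j$ has Hausdorff dimension zero.

Let $\mathcal N_\beta$ be the union of these sets over rational $\delta$ and $v_0$, and over $F,F'$ in a countable dense subset of $L^2(\PP_{\beta,0})$. It has Hausdorff dimension zero. For $v\notin\mathcal N_\beta$, the correlations tend to zero for this dense family, and hence for all $F,F'$.

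For a point observable, repeat the covering argument with $\delta=j^{-1/16}$ at scale $2^j$. By \eqref{eq:sparse-quant}, at most $\exp(Cj^{15/16})$ intervals are needed. The series again converges for every $s>0$, which gives the stated rate.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ergodic}]
In any state $\PP_{\beta,v}$, and for every $\delta>0$,
\[
 \frac1T\int_0^T|\sC_{F,F'}(t,0)|\,dt\le\delta+\frac{\sN_\delta(T)}T\,\|F\|_{L^2}\|F'\|_{L^2}.
\]
By \eqref{eq:sparse}, the left side tends to zero as $T\to\infty$. This is weak mixing.
\end{proof}

\end{document}
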